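\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linktoc=section]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}

\title[Non-algebraic compactifications of $\CC^n$]
{A compactification of complex affine space with algebraic dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $n\geq4$ we construct a compact complex manifold that contains
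$\CC^n$ as the complement of a simple normal crossing divisor and has no
nonconstant meromorphic function. A compactification of $\CC^n$ therefore
need not be rational, uniruled, or Moishezon. We divide a $\CC^*$-bundle
by a contracting lift of a translation, perform a logarithmic
transformation, and blow up three times. Varying the parameters, we find
that the algebraic dimensions of compactifications of $\CC^n$, $n\geq4$,
are exactly $0,1,\dots,n-2$ and $n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro:section}

Is every compactification of $\CC^n$ bimeromorphic to an algebraic
variety? By a compactification we mean a connected compact complex
manifold $X$ with a proper closed analytic subset $D$ such that
$X\setminus D$ is biholomorphic to $\CC^n$. The subject goes back to
Hirzebruch, who asked for the compactifications with second Betti number
one~\cite[Problem~27]{Hirzebruch}. Kodaira proved that every
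compactification of $\CC^2$ is a rational surface~\cite{Kodaira}, and
Morrow classified the boundaries~\cite{Morrow}. In any dimension a
K\"ahler compactification is projective, because the components of $D$
span its second cohomology. Threefolds with $b_2=1$ were studied by
Peternell and Schneider~\cite{PS} and by Furushima, who found
non-projective Moishezon examples~\cite{Furushima}. Li and Zhou showed
that $(\PP^n,\PP^{n-1})$ is the only compactification by a K\"ahler
submanifold~\cite{LiZhou}. See \cite{BrentonMorrow,PSsurvey} for further
background.

These results leave open whether Kodaira's theorem persists for
$n\geq3$, even in the weak form that $X$ is Moishezon. Recall that this
means $a(X)=n$, where the algebraic dimension $a(X)$ is the transcendence
degree of the field of meromorphic functions. To our knowledge, no
compactification with $a(X)<n$ was known in any dimension. The closest
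examples concern $(\CC^*)^2$. It is compactified by Serre's ruled surface
over an elliptic curve~\cite[Ch.~VI, \S3]{Hartshorne} and by certain Hopf
surfaces~\cite{Ueda}. Both have infinite fundamental group, whereas a
compactification of $\CC^n$ is simply connected.

Wang~\cite{Wang}, building on the complex six-sphere of Alp\"oge and
Claude~\cite{AlpogeClaude} and on its description by Engel~\cite{Engel},
obtains a complex rational homology six-sphere with the help of two
operations. The first divides a principal $\CC^*$-bundle by a contracting
lift of a translation of its base. This makes the fibers compact but
creates a loop. The second is a logarithmic transformation along that
loop, which removes it from the fundamental group.

Our construction resembles these two operations, with a translation of an additive group in
place of an elliptic curve. The quotient then contains a dense open set
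biholomorphic to an affine variety, and this set survives the logarithmic
transformation. The simply connected manifolds that arise are not new:
they belong to the family of complex structures on products of spheres
found by Loeb and Nicolau~\cite{LN}, which extends that of Calabi and
Eckmann~\cite{CE}. What we show is that three blow-ups turn them into
compactifications of $\CC^n$.

\begin{theorem}\label{intro:main}
Let $n\geq4$ and $0\leq d\leq n-2$. There are a compact complex manifold
$X$ and a simple normal crossing divisor $D\subset X$ with three
components such that
\[
 X\setminus D\simeq\CC^n,\qquad a(X)=d,
\]
and no compact curve passes through a general point of $X$. For each pair
$(n,d)$ these manifolds represent uncountably many bimeromorphic classes.
In particular, a compactification of $\CC^n$ need not be rational,
uniruled, or Moishezon.
\end{theorem}

The proof is completed in Section~\ref{hom:section}. The range of $d$ is
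optimal, since no compactification has algebraic dimension $n-1$. We do
not settle the case $n=3$. Our examples have $b_2=3$, so the question with
the additional hypothesis $b_2=1$ is not settled here either.

The main difficulty is to pass from the open set
$(\CC^*)^2\times\CC^{n-2}$, which the construction provides, to $\CC^n$.
Two divisors must be added. Adding coordinate hyperplanes would require a
modification along subvarieties whose closures in the compact manifold
are not analytic. We instead add two divisors lying over a single point,
along which the two coordinates of $(\CC^*)^2$ vanish to orders $(1,1)$
and $(1,2)$. These vectors form a basis of $\Z^2$, and the resulting open
set is $\CC^n$. A modification at one point is local, so it can be made
in the compact manifold although its meromorphic functions are not those
of the affine variety. This last step is an affine modification in the
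sense of~\cite{KZ}.

Section~\ref{init:section} constructs $X$ and identifies $X\setminus D$.
Section~\ref{main:section} states the result in terms of the parameters.
Sections~\ref{alg:section}, \ref{cur:section}, and~\ref{hom:section}
study the meromorphic functions, the compact curves, and the integral
homology of $X$. Appendix~\ref{app:gap} excludes algebraic dimension
$n-1$. No result of \cite{Wang,AlpogeClaude,Engel} is used in the proofs.

\section{Construction}\label{init:section}

Fix $n\geq4$, put $m=n-2\geq2$, and choose positive real numbers
$\alpha_1,\dots,\alpha_m$ and $\theta$. Let $M=\cO_{\PP^m}(-1)$. The
complement of its zero section is $M^\times=\CC^{m+1}\setminus\{0\}$, with
coordinates $x=(x_0,\dots,x_m)$. For $t\in\CC$ define
\begin{equation}\label{init:lift}
 F^t(x)=\bigl(e^{-\alpha_1t}(x_0+tx_1),\ e^{-\alpha_1t}x_1,\
              e^{-\alpha_2t}x_2,\ \dots,\ e^{-\alpha_mt}x_m\bigr).
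\end{equation}
This is a one-parameter group, and we write $F=F^1$. When all $\alpha_j$
are equal, $F$ is the scalar $e^{-\alpha_1}$ times a lift of the
translation $x_0/x_1\mapsto x_0/x_1+1$ of the affine space
$\{x_1\neq0\}\subset\PP^m$. Unequal values will serve to lower the
algebraic dimension.

\subsection{The quotient and the logarithmic transformation}

Let $\CC$ act on
\[
 W=M^\times\times(\CC^2\setminus\{0\})\subset\CC^{n+1}
\]
by
\begin{equation}\label{init:flow}
 \varphi_t(x,y_1,y_2)=\bigl(F^tx,\ e^{2\pi it}y_1,\ e^{2\pi i\theta t}y_2\bigr).
\end{equation}
The next statement is a special case of the construction in~\cite{LN}. We
include its short proof.

\begin{proposition}\label{init:quotient}
The action \eqref{init:flow} is free and proper. The quotient $Z=W/\CC$ is
a compact complex manifold of dimension $n$, diffeomorphic to
$S^{2n-3}\times S^3$, and $W\to Z$ is a holomorphic principal
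$\CC$-bundle.
\end{proposition}

\begin{proof}
Put $\|x\|^2=\alpha_1^2|x_0|^2+\sum_{j\geq1}|x_j|^2$ and
$|y|^2=|y_1|^2+|y_2|^2$. For real $s$,
\[
 \frac{d}{ds}\Big|_{s=0}\|F^sx\|^2
 =-2\alpha_1^3|x_0|^2+2\alpha_1^2\re(\bar x_0x_1)
  -2\sum_{j\geq1}\alpha_j|x_j|^2
 \leq-(\min_j\alpha_j)\|x\|^2,
\]
because $2\alpha_1|x_0||x_1|\leq\alpha_1^2|x_0|^2+|x_1|^2$. Hence
$s\mapsto\|F^sx\|$ is a diffeomorphism of $\R$ onto $(0,\infty)$ for
every $x\neq0$.

The element $t=s+ir$ replaces $|y|^2$ by
\[
 e^{-4\pi r}|y_1|^2+e^{-4\pi\theta r}|y_2|^2 .
\]
This is independent of $s$, and as a function of $r$ it is a
diffeomorphism of $\R$ onto $(0,\infty)$. For a given point of $W$ there
is thus a unique $r$ that makes $|y|=1$, and then a unique $s$ that makes
$\|x\|=1$. Both depend smoothly on the point by the implicit function
theorem. So the action gives a diffeomorphism
\[
 \CC\times\Sigma\longrightarrow W,\qquad
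 \Sigma=\{\|x\|=|y|=1\}\simeq S^{2m+1}\times S^3 .
\]
The action is therefore free and proper, with quotient $\Sigma$. Local
holomorphic transversals to the orbits are charts on the quotient and
trivialize $W$ over it.
\end{proof}

To see the resemblance to~\cite{Wang}, take $\theta=1$. The slice $\{y_1=1\}$
identifies the open set $\{y_1\neq0\}\subset Z$ with
$(M^\times/\langle F\rangle)\times\CC$. The slice $\{y_2=1\}$ gives a
second copy, with base coordinate $r=y_1/y_2$. The transition from the
first to the second is
\[
 x\longmapsto F^{(\log r)/2\pi i}(x),
\]
which is single-valued modulo $\langle F\rangle$. Thus $Z$ is obtained
from $(M^\times/\langle F\rangle)\times\PP^1$ by a logarithmic
transformation of multiplicity one along the loop defined by $F$.

\subsection{A quasi-affine open set}

The following coordinate subspaces of $W$ are invariant under
\eqref{init:flow}, and so define connected compact submanifolds of $Z$:
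\[
 H_1=\{x_1=0\},\qquad H_2=\{y_1=0\},\qquad C=\{x_0=x_1=0\}.
\]
Intersecting with $\Sigma$ shows that $C\simeq S^{2n-7}\times S^3$. The
hypothesis $n\geq4$ is needed for $C$ to be nonempty.

Let $Z_1\to Z$ be the blow-up of $C$. Write $D_0$ for the strict transform
of $H_1$, $D_1$ for the exceptional divisor, and $D_2$ for the strict
transform of $H_2$. Put
\[
 V=\bigl\{(x_1,\dots,x_m,y_1,y_2)\in\CC^n:
 (x_1,\dots,x_m)\neq0,\ (y_1,y_2)\neq0\bigr\}.
\]

\begin{lemma}\label{init:slice}
The divisor $D_0+D_1+D_2$ has simple normal crossings. There is a
biholomorphism
\[
 Z_1\setminus D_0\simeq V
\]
under which $D_1$ and $D_2$ correspond to $\{x_1=0\}$ and $\{y_1=0\}$.
\end{lemma}

\begin{proof}
Let $W_1$ be the blow-up of $W$ along $\{x_0=x_1=0\}$. Since $W\to Z$ is
locally a product, $W_1\to Z_1$ is again a principal $\CC$-bundle. In
each standard chart of $W_1$, the preimages of those $D_i$ that meet the
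chart are distinct coordinate hyperplanes. This proves the first
assertion.

The complement of the preimage of $D_0$ is the chart in which
$x_0=\tau x_1$. There $x\neq0$ is equivalent to $(x_1,\dots,x_m)\neq0$,
so the chart is $\CC\times V$, with $\tau$ as the first coordinate. The
preimages of $D_1$ and $D_2$ are $\{x_1=0\}$ and $\{y_1=0\}$. By
\eqref{init:lift}, the element $t\in\CC$ sends $\tau$ to $\tau+t$. Each
orbit in the chart therefore meets $\{\tau=0\}\simeq V$ exactly once, and
does so transversally.
\end{proof}

All three blow-ups will be centered over $H_1\cup H_2$. We note that the
lemma gives
\begin{equation}\label{init:torus}
 Z\setminus(H_1\cup H_2)\simeq\{x_1y_1\neq0\}
 =(\CC^*)^2\times\CC^{n-2}.
\end{equation}

\subsection{The toric modification}

We first work in $A=\CC^n$, with coordinates $(p,q,c)$, where
$c\in\CC^{n-2}$. Let $A_1\to A$ be the blow-up of the origin. The
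exceptional divisor meets the strict transform of $\{q=0\}$ in a
submanifold $L\simeq\PP^{n-2}$. Let $A_2\to A_1$ be the blow-up of $L$.
The composite $A_2\to A$ is an isomorphism away from the origin.

\begin{lemma}\label{init:toric}
The strict transforms of $\{p=0\}$ and $\{q=0\}$ in $A_2$ are smooth and
meet transversally. The complement of their union is $\CC^n$, with
coordinates $(u,v,s)$, $s\in\CC^{n-2}$, in which the map to $A$ is
\begin{equation}\label{init:monomial}
 p=uv,\qquad q=u^2v,\qquad c=uv\,s .
\end{equation}
The image of this map is $\{pq\neq0\}\cup\{0\}$.
\end{lemma}

\begin{proof}
Each blow-up is centered at a coordinate subspace in the standard charts,
and the two strict transforms remain distinct coordinate hyperplanes.
This gives the first assertion.

Let $T\subset A_1$ be the strict transform of $\{p=0\}$. Its complement is
the chart $\CC^n$ with coordinates $(p,q',s)$, where
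\[
 q=pq',\qquad c=ps.
\]
In this chart $L=\{p=q'=0\}$, and the strict transform of $\{q=0\}$ is
$\{q'=0\}$. Since $L$ is not contained in $T$, the strict transform of
$T$ in $A_2$ is its full preimage. Removing it from $A_2$ leaves the
blow-up of our chart along $\{p=q'=0\}$. Removing also the strict
transform of $\{q'=0\}$ leaves the chart in which
\[
 q'=u,\qquad p=uv .
\]
This is $\CC^n$, and substitution gives \eqref{init:monomial}. The map
sends $\{uv=0\}$ to the origin. It sends $\{uv\neq0\}$ isomorphically
onto $\{pq\neq0\}$, with inverse $u=q/p$, $v=p^2/q$, $s=c/p$.
\end{proof}

Regard $V$ as an open subset of $A$ by setting
\[
 p=x_1,\qquad q=y_1,\qquad c=(x_2-1,\dots,x_m-1,\ y_2-1).
\]
The origin of $A$ is the point $o$ at which $x_1=y_1=0$ and all other
coordinates equal one. Since $m\geq2$, we have
\begin{equation}\label{init:contained}
 \{pq\neq0\}\cup\{o\}\subset V .
\end{equation}
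By Lemma~\ref{init:slice}, $o$ is a point of $Z_1\setminus D_0$. Let $X$
be obtained from $Z_1$ by blowing up $o$ and then $L$. Let $D\subset X$
be the union of the strict transforms of $D_0$, $D_1$, and $D_2$.

\begin{proposition}\label{init:affine}
The manifold $X$ is compact, $D$ is a simple normal crossing divisor with
three components, and $X\setminus D$ is biholomorphic to $\CC^n$.
\end{proposition}

\begin{proof}
We obtained $X$ from the compact manifold $Z$ by three blow-ups with
smooth compact centers. The divisor $D$ has simple normal crossings away
from the fiber over $o$ by Lemma~\ref{init:slice}, and near that fiber by
Lemma~\ref{init:toric}.

Removing the strict transform of $D_0$ from $X$ leaves the preimage of
$V$ in $A_2$. So $X\setminus D$ consists of those points of $A_2$ that lie
over $V$ and on neither of the strict transforms of $\{p=0\}$ and
$\{q=0\}$. By Lemma~\ref{init:toric} and \eqref{init:contained}, the
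second condition implies the first. Hence $X\setminus D$ is the whole of
the chart $\CC^n$ in Lemma~\ref{init:toric}.
\end{proof}

\section{Main result}\label{main:section}

Write $X=X_n(\alpha,\theta)$ and $Z=Z_n(\alpha,\theta)$ for the manifolds
of Section~\ref{init:section}, and put
\begin{equation}\label{main:d}
 d(\alpha,\theta)=n-\dim_\Q(\Q\alpha_1+\dots+\Q\alpha_{n-2})
                   -\dim_\Q(\Q+\Q\theta).
\end{equation}

\begin{theorem}\label{main:theorem}
For every $n\geq4$ and all positive $\alpha_1,\dots,\alpha_{n-2},\theta$,
the manifold $X_n(\alpha,\theta)$ is a compactification of $\CC^n$ by a
simple normal crossing divisor with three components. It has the
following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Its algebraic dimension is $d(\alpha,\theta)$.
\item No compact curve meets the dense open set
 $\{uv\neq0\}\subset\CC^n$.
\item The manifolds $X_n(\rho\alpha,\theta)$, $\rho>0$, represent
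 uncountably many bimeromorphic classes.
\item Its second Betti number is three. For $n\geq5$ it is not homotopy
 equivalent to a compact K\"ahler or Moishezon manifold.
\end{enumerate}
\end{theorem}

For example, take $n=4$, $\alpha=(1,\sqrt2)$, and $\theta=\sqrt2$. Then
$X$ is a compactification of $\CC^4$ on which every meromorphic function
is constant. It is a threefold blow-up of a complex structure on
$S^5\times S^3$, and the map from $\CC^4$ to that manifold is
\[
 (u,v,s_1,s_2)\longmapsto
 \bigl[(0,\ uv,\ 1+uvs_1),\ (u^2v,\ 1+uvs_2)\bigr].
\]

\begin{corollary}\label{main:range}
For $n\geq4$, an integer is the algebraic dimension of a compactification
of $\CC^n$ if and only if it belongs to $\{0,1,\dots,n-2\}\cup\{n\}$.
\end{corollary}

The first assertion of the theorem is Proposition~\ref{init:affine}. Part
(i) is proved in Section~\ref{alg:section}, parts (ii) and (iii) in
Section~\ref{cur:section}, and part (iv) in Section~\ref{hom:section},
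where we also deduce the corollary.

\section{The algebraic dimension}\label{alg:section}

Blowing up does not change the field of meromorphic functions, so we may
work on $Z$. Write $z=(z_1,\dots,z_n)=(x_1,\dots,x_m,y_1,y_2)$. The action
$\varphi_t$ multiplies $z_j$ by $e^{\mu_jt}$, where
\[
 (\mu_1,\dots,\mu_n)=(-\alpha_1,\dots,-\alpha_m,\ 2\pi i,\ 2\pi i\theta).
\]
The vector field generating the action is $\xi=\xi'+\xi''$, where
\[
 \xi'=\mu_1x_0\frac{\partial}{\partial x_0}
       +\sum_{j=1}^n\mu_jz_j\frac{\partial}{\partial z_j},
 \qquad
 \xi''=x_1\frac{\partial}{\partial x_0}.
\]
These two fields commute. With $\omega=1+i$ we have
\begin{equation}\label{alg:poincare}
 \re(\omega\mu_j)<0\qquad(1\leq j\leq n).
\end{equation}
Thus $\xi$ lies in the Poincar\'e domain, and we follow the usual argument
for such vector fields. Put
\[
 R=\Bigl\{k\in\Z^n:\sum_jk_j\mu_j=0\Bigr\}.
\]

\begin{proposition}\label{alg:field}
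The field of meromorphic functions on $Z$ is generated over $\CC$ by the
monomials $z^k$ with $k\in R$. Consequently $a(X)=a(Z)=d(\alpha,\theta)$.
\end{proposition}

\begin{proof}
These monomials are invariant, so they descend to $Z$. Conversely, let
$h\neq0$ be a meromorphic function on $Z$, and pull it back to $W$. The
complement of $W$ in $\CC^{n+1}$ is a union of two linear subspaces of
codimension at least two. By Levi's extension theorem, $h$ extends
meromorphically to $\CC^{n+1}$. Write its germ at the origin as $P/Q$,
with $P$ and $Q$ coprime holomorphic germs. From $\xi h=0$ we get
$Q\,\xi P=P\,\xi Q$. Hence there is a holomorphic germ $g$ with
\[
 \xi P=gP,\qquad \xi Q=gQ.
\]

By \eqref{alg:poincare}, the linear maps $\varphi_{\omega s}$ tend to
zero exponentially as $s\to+\infty$. Therefore
\[
 G=\omega\int_0^\infty\bigl(g\circ\varphi_{\omega s}-g(0)\bigr)\,ds
\]
is holomorphic near the origin, and
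\[
 \xi G=\int_0^\infty\frac{d}{ds}(g\circ\varphi_{\omega s})\,ds=g(0)-g .
\]
After multiplying $P$ and $Q$ by $e^G$, we may assume that
$\xi P=\kappa P$ and $\xi Q=\kappa Q$ for the constant $\kappa=g(0)$.

The fields $\xi'$ and $\xi''$ preserve the space of homogeneous
polynomials of each degree. On it, $\xi'$ is diagonalizable and $\xi''$
is nilpotent. As they commute, an eigenvector of $\xi$ with eigenvalue
$\kappa$ is an eigenvector of $\xi'$ with the same eigenvalue and is
annihilated by $\xi''$. Apply this to the homogeneous components of $P$
and $Q$. We find that neither series involves $x_0$, and that every
monomial $z^k$ occurring in them satisfies $\sum k_j\mu_j=\kappa$. By
\eqref{alg:poincare}, only finitely many $k\in\Z_{\geq0}^n$ satisfy this
equation. Dividing $P$ and $Q$ by one such monomial expresses $h$ as a
rational function of the $z^k$ with $k\in R$. The identity holds near the
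origin, hence everywhere.

The monomials attached to a basis of $R$ are algebraically independent,
so $a(Z)$ is the rank of $R$. This rank is $n-\dim_\Q\sum_j\Q\mu_j$. Since
$\mu_1,\dots,\mu_m$ are real and the other two weights are purely
imaginary, it equals \eqref{main:d}.
\end{proof}

\section{Compact curves}\label{cur:section}

\begin{proposition}\label{cur:general}
No compact curve in $X$ meets $\{uv\neq0\}\subset\CC^n$.
\end{proposition}

\begin{proof}
The map $X\to Z$ identifies this open set with $Z\setminus(H_1\cup H_2)$.
An irreducible compact curve meeting it would map onto a curve
$\Gamma\subset Z$ contained in neither $H_1$ nor $H_2$. By
Proposition~\ref{init:quotient}, $H^2(Z;\Z)=0$, so
$H_1\cdot\Gamma=H_2\cdot\Gamma=0$. Positivity of intersections then shows
that $\Gamma$ is disjoint from $H_1\cup H_2$. This is impossible, because
the complement \eqref{init:torus} is Stein.
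\end{proof}

To distinguish bimeromorphic classes, we look at the curves of genus at
most one in $Z$. Put $\theta_1=1$ and $\theta_2=\theta$.

\begin{lemma}\label{cur:low}
Let $B$ be a compact Riemann surface with a nonconstant holomorphic map
to $Z$. Then $B\not\simeq\PP^1$. If $B$ has genus one, it is isogenous to
\[
 \CC/(\Z\alpha_j+2\pi i\theta_k\Z)
\]
for some $1\leq j\leq m$ and $k\in\{1,2\}$.
\end{lemma}

\begin{proof}
Let $\beta\in H^1(B,\cO_B)$ be the class of the pullback of the principal
bundle $W\to Z$. If $\beta=0$, the map lifts to $W\subset\CC^{n+1}$ and
is constant. So $\beta\neq0$, and $B\not\simeq\PP^1$.

Suppose that a coordinate is not identically zero over $B$ and that
$\varphi_t$ multiplies it there by $e^{\mu t}$. It then defines a nonzero
holomorphic section of the line bundle $\exp(\pm\mu\beta)$, the sign
depending only on conventions. This bundle has degree zero and is
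therefore trivial. By the exponential sequence,
\[
 \mu\beta\in H^1(B,2\pi i\Z).
\]
This applies to one of $y_1,y_2$. It also applies to one of
$x_1,\dots,x_m$, unless they all vanish identically over $B$. In that
case it applies to $x_0$, with $\mu=-\alpha_1$.

Hence $H^1(B,2\pi i\Z)$ contains $\alpha_j\beta$ and
$2\pi i\theta_k\beta$ for some $j$ and $k$. These elements are linearly
independent over $\R$. In genus one they span a sublattice of finite
index, and the assertion follows from
$B\simeq\Pic^0(B)=H^1(B,\cO_B)/H^1(B,2\pi i\Z)$.
\end{proof}

\begin{proposition}\label{cur:many}
The manifolds $X_n(\rho\alpha,\theta)$, $\rho>0$, represent uncountably
many bimeromorphic classes.
\end{proposition}

\begin{proof}
We first recall why a meromorphic map from a compact complex manifold to
$Z$ is holomorphic. By Hironaka's theorem, it becomes holomorphic after
finitely many blow-ups with smooth centers~\cite[\S2]{Ueno}. The fibers of
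the last blow-up are projective spaces. By Lemma~\ref{cur:low} the map is
constant on them, so it descends, and we conclude by induction. It follows
that two of the manifolds $X_n(\rho\alpha,\theta)$ are bimeromorphic only
if the corresponding manifolds $Z_n(\rho\alpha,\theta)$ are biholomorphic.

The equations $x_1=\dots=x_m=y_2=0$ define a curve in
$Z_n(\rho\alpha,\theta)$. Normalizing $y_1=1$ identifies it with the
elliptic curve $\CC^*/\langle e^{-\rho\alpha_1}\rangle$. As $\rho$ varies,
these curves fall into uncountably many isomorphism classes. By
Lemma~\ref{cur:low}, any one of the manifolds $Z$ contains elliptic curves
from only countably many isomorphism classes. Hence uncountably many
biholomorphism classes of $Z$ occur.
\end{proof}

\section{The integral homology}\label{hom:section}

\begin{proposition}\label{hom:groups}
The manifold $X$ is simply connected. Its integral homology is
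torsion-free, with Poincar\'e polynomial
\begin{equation}\label{hom:polynomial}
 (1+t^3)\bigl(1+t^2+t^{2n-5}+t^{2n-3}\bigr)
 +2\bigl(t^2+t^4+\dots+t^{2n-2}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Blow-ups along smooth centers preserve the fundamental group, and
$Z\simeq S^{2n-3}\times S^3$ is simply connected. Blowing up a submanifold
$Y$ of complex codimension $e$ adds the direct summand
$\bigoplus_{j=1}^{e-1}H_{k-2j}(Y;\Z)$ to the $k$th homology group.

The manifold $Z$ contributes $(1+t^3)(1+t^{2n-3})$. The first center
$C\simeq S^{2n-7}\times S^3$ has codimension two and contributes
$t^2(1+t^3)(1+t^{2n-7})$. The point $o$ contributes
$t^2+\dots+t^{2n-2}$. The last center $L\simeq\PP^{n-2}$ has codimension
two and contributes the same sum. All these groups are free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:theorem}]
By Proposition~\ref{init:affine}, $X$ is a compactification of the stated
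kind. Parts (i), (ii), and (iii) are Propositions~\ref{alg:field},
\ref{cur:general}, and~\ref{cur:many}. Formula \eqref{hom:polynomial}
gives $b_2(X)=3$, and $b_3(X)=1$ when $n\geq5$. The third Betti number of
a compact K\"ahler or Moishezon manifold is even, by the Hodge
decomposition. This proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main} and
Corollary~\ref{main:range}]
In \eqref{main:d}, the first dimension takes every value from $1$ to
$n-2$, and the second independently takes the values $1$ and $2$. Thus
$d(\alpha,\theta)$ takes every value from $0$ to $n-2$. It is unchanged
when $\alpha$ is replaced by $\rho\alpha$, so Theorem~\ref{intro:main}
follows from Theorem~\ref{main:theorem}. The value $n$ is attained by
$\PP^n$, and the value $n-1$ is excluded by
Proposition~\ref{app:excluded}.
\end{proof}

\appendix
\section{Algebraic dimension $n-1$}\label{app:gap}

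The following is a standard consequence of the existence of the algebraic
reduction.

\begin{proposition}\label{app:excluded}
No compactification of $\CC^n$ has algebraic dimension $n-1$.
\end{proposition}

\begin{proof}
Let $(X,D)$ be a compactification with $a(X)=n-1$. By
\cite[\S3]{Ueno} there are a modification $\nu:X'\to X$, with $X'$
smooth, and a surjective holomorphic map $f:X'\to Y$ with connected fibers
onto a projective manifold of dimension $n-1$, such that every
meromorphic function on $X'$ is pulled back from $Y$. After further
blow-ups we may assume that $D'=\nu^{-1}(D)$ is a divisor.

A general fiber $\Gamma$ of $f$ is a smooth connected curve. It is
contained neither in $D'$ nor in the exceptional set of $\nu$. Its image
in $X$ is then a compact curve, which cannot lie in $\CC^n$. Thus
$D'\cdot\Gamma>0$. For large $k$, the line bundle $N=\cO_{X'}(kD')$ has at
least two independent sections on a general fiber. By Grauert's direct
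image and base change theorems, $f_*N$ is coherent, and its general fiber
is $H^0(\Gamma,N|_\Gamma)$.

Since $Y$ is projective, $f_*N\otimes\mathcal A$ is generated by global
sections for a suitable ample line bundle $\mathcal A$. We obtain two
sections of $N\otimes f^*\mathcal A$ whose ratio is nonconstant on a
general fiber of $f$. This meromorphic function is not pulled back from
$Y$, a contradiction.
\end{proof}

\end{document}
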